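# Complex curves of prescribed isotopy type in a fixed Stein domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hayden proved that the boundary of a smooth complex curve in a Stein domain of complex dimension two is quasipositive with respect to a positive allowable open book. We prove the converse. It follows from a stronger theorem: every positive ascending surface in a Stein domain is isotopic to a complex curve, with no change to the domain or its complex structure. We deduce that the set of isotopy classes of embedded complex curves is invariant under Stein homotopy, and that every relative second homology class contains an embedded holomorphic disc.

## 1. Introduction

A *Stein domain* is a compact set $X=\{\rho\le b\}$ in a Stein surface $(M,J)$, where $\rho$ is smooth and strictly plurisubharmonic (psh) near $X$ and $b$ is a regular value. Put $X_t=\{\rho\le t\}$. The form $\alpha=-d\rho\circ J$ defines the contact structure $\xi$ on each regular level.

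A compact, oriented, properly embedded surface in $X$ is *admissible* if it is transverse to $\partial X$ and its boundary is positively transverse to $\xi$. *Isotopy* means isotopy through admissible surfaces, so it restricts to a transverse isotopy of the boundary link. Let $\mathcal S(X)$ be the set of isotopy classes.

A *curve near* a compact set is a closed smooth complex curve in a neighbourhood of that set. A *complex curve in $X$* is $C\cap X$, where $C$ is a curve near $X$ transverse to $\partial X$. Complex curves are admissible. Their classes form a subset $\mathcal C(X)\subset\mathcal S(X)$.

Following [BO, H], an admissible surface $\Sigma$ is *positive ascending* if:

- it avoids the critical points of $\rho$, and $\rho|_\Sigma$ is Morse;
- $d\rho\wedge\alpha>0$ on $\Sigma$ at regular points of $\rho|_\Sigma$;
- at each critical point of $\rho|_\Sigma$, its tangent plane is a complex line with the complex orientation.

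### Previous results

For the round ball, the links bounding complex curves are exactly the quasipositive links, by Rudolph [R] and Boileau–Orevkov [BO]. Hayden [H, Theorem 1.1] proved that the boundary of a complex curve in any Stein domain is quasipositive with respect to a positive allowable open book. This means that it is a braid whose pointed monodromy is a product of positive half-twists and positive Dehn twists along homologically nontrivial curves. He also proved:

> **[H, Corollary 5.3].** A transverse link in $(Y,\xi)$ is quasipositive with respect to a positive allowable open book if and only if it bounds a positive ascending surface in some Stein filling of $(Y,\xi)$.

His surfaces can be made symplectic. He left open whether they can be made complex, even after deforming the Stein structure. An unpublished result of Hedden for planar open books is reported in [H].

More recently, Aranda, Cahn, Roy and Zhang [ACRZ] gave combinatorial descriptions of positive ascending surfaces. Breen, Roy and Wang [BRW] constructed Stein structures on positive allowable nearly Lefschetz fibrations, which arise as complements of multisections. They also extended the Boileau–Orevkov theorem to products of surfaces with planar fibre. These results do not produce complex curves in the original domain.

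### New results

**Theorem A.** *Let $(X,J)$ be a Stein domain with $\rho$ Morse. An admissible surface in $X$ is isotopic to a $J$-complex curve if and only if it is isotopic to a positive ascending surface.*

The "if" direction is new. Neither $X$ nor $J$ is deformed.

**Theorem B.** *Let $J_s$, $0\le s\le1$, be a smooth family of complex structures, each making $X$ a Stein domain. The induced bijection $\mathcal S(X,J_0)\to\mathcal S(X,J_1)$ maps $\mathcal C(X,J_0)$ onto $\mathcal C(X,J_1)$.*

**Corollary C.** *A transverse link type in $(Y,\xi)$ bounds a smooth complex curve in some Stein filling if and only if it is quasipositive with respect to a positive allowable open book. If it bounds a complex curve in one filling, it does so in every Stein deformation equivalent filling.*

**Corollary D.** *In a connected Stein domain $X$, every class in $H_2(X,\partial X;\mathbb Z)$ is represented by a properly embedded holomorphic disc.*

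We make no claim about arbitrary symplectic surfaces, and our isotopies are not asserted to be symplectic.

The main new tool is Theorem 3.1, which carries a complex curve across a collar of any size while preserving its isotopy class. The proof uses Grauert's bump method. Pushing the boundary of a curve outward by shears is an idea from the embedding theory of Riemann surfaces; see [FW] and the related work [AL]. What we add is control of the isotopy class. Section 4 adapts Eliashberg's handle construction [E, CE1]. The bands in Section 5 come from smoothing nodes, in the spirit of [R].

## 2. Tools

**Transport.** By Gray's theorem, a smooth path of compact 4-manifolds with contact boundary induces a bijection between the sets $\mathcal S$ at its ends. It depends only on the homotopy class of the path. A smooth family of admissible surfaces has constant class under this *transport*. An isotopy of admissible surfaces extends to an ambient isotopy that is contact on the boundary.

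**General position.** Holomorphic vector fields on $M$ realize all 1-jets. Composing their short-time flows and applying Sard's theorem gives the following. A curve near a compact set can be made transverse to finitely many given real submanifolds by an injective holomorphic map arbitrarily close to the identity. If $\rho$ is Morse, we can also arrange that the curve avoids its critical points and that $\rho$ restricts to a Morse function on it. The curve is then positive ascending. This proves the "only if" part of Theorem A; compare [H, §4.1].

We quote two further results.

**Splitting** [F, Theorem 4.1]. *Let $A,B$ be compact sets in a complex manifold. Suppose that $A\cup B$ has a basis of Stein neighbourhoods and that $\overline{A\setminus B}\cap\overline{B\setminus A}=\emptyset$. Let $\Phi_N$ be injective holomorphic maps converging uniformly to the identity on a neighbourhood of $A\cap B$. For large $N$ there are injective holomorphic maps $\alpha_N,\beta_N$, on fixed neighbourhoods of $A,B$ respectively, that converge to the identity and satisfy $\Phi_N\circ\alpha_N=\beta_N$ on a fixed neighbourhood of $A\cap B$.*

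Call $\varphi$ *elementary* on a complex cobordism $W$ if it is a strictly psh Morse function with one critical point and with $\partial_\pm W$ as regular levels. Take gradients in the Kähler metric defined by $\varphi$. The stable disc is isotropic and meets $\partial_-W$ in an isotropic sphere $\Lambda(\varphi)$. Away from the stable and unstable discs, gradient lines define contactomorphisms between levels.

**Moving attaching spheres** [CE2, Proposition 4.8; CE1, Chapter 10]. *If $\varphi_0$ is elementary and $\Lambda_s$ is an isotropic isotopy of $\Lambda(\varphi_0)$, there is a smooth family of elementary functions $\varphi_s$, for the same complex structure, with $\Lambda(\varphi_s)=\Lambda_s$.*

## 3. Crossing a collar

**Theorem 3.1.** *Let $\rho$ be a smooth psh function on an open subset of $M$, with $X_b$ compact. Suppose that $\rho$ is strictly psh and has no critical points on $\rho^{-1}[a,b]$. Then transport along the sublevel sets maps $\mathcal C(X_a)$ into $\mathcal C(X_b)$.*

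Fix $a'<a$ and $b'>b$ so that the hypotheses hold on $[a',b']$, shrinking the open set if necessary.

### 3.1. Domains with corners

A *cornered domain* is a compact set
$$D=\{R_0\le0,\dots,R_m\le0\},\qquad X_{a'}\subset\operatorname{int}D,\quad D\subset\operatorname{int}X_{b'},$$
where the $R_i$ are smooth psh functions near $D$. Call $R_i$ *active* at $p\in D$ if $R_i(p)=0$. Wherever some function is active, we require a vector on which $d\rho$ and all active $dR_i$ are positive.

A curve $C$ near $D$ is *transverse to $D$* if, at every $p\in C\cap D$, no convex combination of active differentials vanishes on $T_pC$. Equivalently, some vector in $T_pC$ decreases all active functions. Both conditions are open.

For large $L$, round the corners by setting
$$D^L=\Big\{L^{-1}\log\sum_i e^{LR_i}+L^{-1}e^\rho\le0\Big\}.$$
Along $\partial D^L$, the differential of this function is a convex combination of nearly active $dR_i$, up to an error tending to zero. So $D^L$ is a smooth strictly pseudoconvex domain whose boundary is transverse to $C$.

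Rounding $D\cap X_t$, as $t$ decreases from $b'$ to $a'$, connects $D^L$ to $X_{a'}$. Transport along this path defines a class
$$[D,C]\in\mathcal S(X_{a'}).$$
The construction is uniform in compact families. Thus $[D,C]$ is locally constant as the functions and the transverse curve vary. It is unchanged by adding or deleting a nowhere active inequality. For $D=X_t$ it is the usual transported class.

We will also impose local inequalities $x\le k(y)$, where $x+iy$ is holomorphic on a chart and the part of the domain where $x-k(y)\ge-\delta$ is compact in that chart. We represent such an inequality by $R=\chi(x-k(y))$, where $\chi$ is constant below $-\delta/2$ and
$$\chi(0)=0<\chi'(0),\qquad \chi'\ge0,\qquad \chi''\ge(\sup|k''|)\chi'.$$
Then $R$ is psh and extends by a constant outside the chart. The choices of $\chi$ form a convex set, so they do not affect the class.

### 3.2. Removing a cut

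Near any point of $\rho^{-1}[a,b]$, we can absorb the holomorphic quadratic part of $\rho$ into a coordinate. This gives a coordinate ball $U\Subset\rho^{-1}(a',b')$ on whose closure $\rho$ has positive definite real Hessian. Shrink $U$ so that $d\rho$ makes an angle less than $\pi/8$ with a constant covector, called the *axis*.

Let $D_0=\{r_0\le0\}$, where $r_0$ is psh and $C^2$-close to $\rho-t$ for some $t\in[a,b]$. In particular, on $\overline U$ its Hessian is positive definite and its differential is within $\pi/4$ of the axis. A *cut* is a real affine function on $\overline U$ that is negative on $D_0\cap\partial U$ and whose differential makes an angle less than $\pi/4$ with the axis. For cuts $r_1,\dots,r_m$, put
$$D(r_1,\dots,r_m)=D_0\setminus\bigcup_{i\ge1}\{p\in U:r_i(p)>0\}.$$
This is a cornered domain.

**Lemma 3.2.** *Let $r_1,\dots,r_m,x$ be cuts, and let $C$ be transverse to $D^-=D(r_1,\dots,r_m,x)$. After an arbitrarily small change of $r_1,\dots,r_m$, there is a curve $C'$ transverse to $D=D(r_1,\dots,r_m)$ with $[D,C']=[D^-,C]$.*

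*Proof.* **Step 1: general position.** Shrink the neighbourhood on which $C$ is defined so that $C$ is transverse to $\{r_0=0\}$. Add small generic constants to $r_1,\dots,r_m$. Then any collection of the functions $r_0,\dots,r_m$ has independent differentials along its common zero set, both in $U$ and in $C\cap U$.

Write $x=\operatorname{Re}z$ with $z=x+iy$ complex affine, and perturb $z$ generically. Complete it to affine coordinates $(z,w)$. The compact set $T=C\cap D\cap U\cap\{x=0\}$ then has these properties:

1. $dz|_C\ne0$ along $T$.
2. $T\cap\partial D$ consists of finitely many points $p_j$. At each, exactly one function $r_i$ is active. It satisfies $\partial r_i/\partial w\ne0$ and $dr_i|_C=\operatorname{Re}(\kappa_j\,dz)$, with $\operatorname{Re}\kappa_j\ne0$ and $\operatorname{Im}\kappa_j\neq0$.
3. The values $z(p_j)=iy_j$ are distinct.

Indeed, a generic constant term makes $\{x=0\}$ avoid the critical points of $z|_C$ and the intersections of the real curves $C\cap\{r_i=0\}$. Every other failure imposes at least two independent real conditions on $z$ at one point of these curves, or three conditions at a pair of points. Sard's theorem excludes these failures.

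Fix $\delta>0$ with $x<-2\delta$ on $D_0\cap\partial U$.

**Step 2: bending the cut.** For small $\epsilon\ll\delta$, choose a smooth function $k$ with $|k|<\epsilon$ and $k(y_j)=0$. On fixed disjoint neighbourhoods of the $y_j$, require the following.

- If $\operatorname{Re}\kappa_j>0$, then $k=0$.
- If $\operatorname{Re}\kappa_j<0$, then $k'\operatorname{Im}\kappa_j>-\epsilon$ and $k'(y_j)\operatorname{Im}\kappa_j>|\operatorname{Re}\kappa_j|$.

In the second case, $k$ is steep on a very short interval and returns slowly to zero.

Replace $x\le0$ by $x\le sk(y)$, for $0\le s\le1$. These domains are cornered, because the Euclidean gradient of $x$ annihilates $dy$ and increases $\rho$ and every $r_i$.

The curve stays transverse. At points of the cut inside $\operatorname{int}D$, this follows from property 1. Near $p_j$, the arc $C\cap\partial D$ has the form $y=e(x)$, with $e'(0)=\operatorname{Re}\kappa_j/\operatorname{Im}\kappa_j$. Along it, $x-sk(y)$ has derivative $1-sk'e'>0$. So the arc crosses the cut only at $p_j$, and does so transversally.

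For $s=1$, the covectors $d(x-k(y))$ and $\operatorname{Re}(\kappa_jdz)$ have inner product
$$\operatorname{Re}\kappa_j+k'(y_j)\operatorname{Im}\kappa_j>0.$$
Choose $L$ with $|z|<L$ on $\overline U$, and approximate $k$ by a polynomial on $[-L,L]$. The crossings move slightly; we keep their names.

Map $\{-L<x<k(y),\ |y|<L\}$ conformally onto the left half-plane, sending a point of its left edge to infinity. By Schwarz reflection, this map extends conformally across the right edge. Call the resulting coordinate $\zeta=\sigma+i\tau$.

The cut is now $\sigma\le0$. Redefine $T$ using $\sigma=0$, and redefine $\kappa_j$ by $dr_i|_C=\operatorname{Re}(\kappa_jd\zeta)$. Conformality gives
$$\operatorname{Re}\kappa_j>0,\qquad \operatorname{Im}\kappa_j\ne0. \tag{1}$$
For small $|c|$, the inequality $\sigma\le c$ has the form $x\le k_c(y)$. Each $r_i$ is still convex in $w$.

**Step 3: a consequence of convexity.** The set $T$ is a compact 1-manifold with boundary on which $\tau$ is a local coordinate. It is therefore a finite disjoint union of arcs
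$$\{(i\tau,h(i\tau)):\tau\in I\}.$$
Here $h$ is holomorphic near $iI$, its graph lies in $C$, and the endpoints are among the $p_j$. We claim:

> $(*)$ Let $p=(\zeta,h(\zeta))\in T$ and $q=p+(0,g)\in D\cap U$. Let $r$ be a convex combination of the $r_i$ active at $q$, and write $dr_q=\operatorname{Re}(\mu\,d\zeta+\nu\,dw)$. If $\operatorname{Re}(\nu g)\le0$, then $\nu\ne0$ and $\operatorname{Re}(\mu+\nu h'(\zeta))>0$.

By convexity,
$$0\ge r(p)\ge r(q)-\operatorname{Re}(\nu g)\ge0.$$
So equality holds throughout. It follows that $p=p_j$ for some $j$ and that $r$ is the unique function active there. If $r=r_0$, strict convexity gives $q=p$. Otherwise $r$ is affine in $(z,w)$. In both cases $dr_q=dr_p$, and $(*)$ follows from property 2 and (1).

The hypotheses of $(*)$ are closed conditions on $p$, $q$ and the weights, while its conclusion is open. By compactness, $(*)$ remains true after extending each $I$ to a slightly longer closed interval $I^+$.

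Let $I_\pm$ be the outer halves of the two added intervals. Choosing the extensions short, and then $\eta>0$ small, we obtain:

- **(a)** The graphs over $[-\eta,\eta]+iI^+$ are disjoint, lie in $U$, and cover $C\cap D\cap\{|\sigma|\le\eta\}$.
- **(b)** On the graph over $[-\eta,\eta]+iI_\pm$, the function $r$ active at the adjacent endpoint $p_j$ satisfies $r\ge c_0>0$ and $\operatorname{Re}(r_w/r_w(p_j))>0$.
- **(c)** $C$ is transverse to $D\cap\{\sigma\le c\}$ for $|c|\le\eta$.

**Step 4: shearing and gluing.** Define
$$\Phi_N(\zeta,w)=(\zeta,w+e^{N\zeta}).$$
For large $N$, choose $\tau_\pm\in I_\pm$ so that $r_w(p_j)e^{iN\tau_\pm}$ is positive real. Let $C^N$ consist of $C\cap U\cap\{\sigma\le-\eta\}$ and the graphs over $[-\eta,\eta]+i[\tau_-,\tau_+]$.

On the edges $\tau=\tau_\pm$, convexity and (b) give
$$r(\zeta,h+e^{N\zeta})\ge r(\zeta,h)+2\operatorname{Re}(r_we^{N\zeta})\ge c_0$$
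whenever the image point is in $U$. The edge $\sigma=\eta$ is mapped outside $U$. The remaining edges of $C^N$ lie in $\{\sigma\le-\eta\}$, where $\Phi_N\to\mathrm{id}$, and stay a fixed distance from
$$B=D\cap U\cap\{x\ge-2\delta\}.$$
Hence $\Phi_N(C^N)$ is a closed smooth curve in a neighbourhood of $B$ independent of $N$.

Put $A=D\setminus\{p\in U:x(p)>-\delta\}$. We may assume $\sigma<-\eta$ near $A\cap B$. The set $A\cup B=D$ has a Stein neighbourhood basis, since it is defined by psh inequalities in a Stein manifold. Apply the splitting theorem. The curves
$$\alpha_N^{-1}(C)\ \text{ near }A,\qquad \beta_N^{-1}\Phi_N(C^N)\ \text{ near }B$$
glue to a curve $C_N$ near $D$. Precomposing $\alpha_N$ and $\beta_N$ with the same small generic map, we may assume that $C_N$ is transverse to every stratum of $\partial D$.

Put $\sigma_N=\sigma\circ\beta_N$, and let $D[c]$ be $D$ cut by $\sigma_N\le c$. Near $D\cap\{\sigma\le-\eta\}$, the curves $C_N$ converge smoothly to $C$. So for large $N$, the curve $C_N$ is transverse to $D[-\eta]$ and
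$$[D[-\eta],C_N]=[D^-,C]. \tag{2}$$

**Step 5: every tangency is the birth of a component.** Put $Z=C_N\cap D$ and $Z_c=Z\cap D[c]$. Call a point of $Z$ with $\sigma_N=c\in[-\eta,\eta]$ *bad* if $C_N$ is not transverse to $D[c]$ there. We claim that, for large $N$, every bad point at level $c$ is isolated in $Z_c$.

Apply $\beta_N$. The functions $r_i\circ\beta_N^{-1}$ converge to $r_i$ in $C^2$ near $B$. A bad point becomes
$$q=(\zeta,h(\zeta)+g),\qquad g=e^{N\zeta}.$$
For some convex combination $r$ of the active functions $r_i\circ\beta_N^{-1}$, the function
$$F(\zeta)=r(\zeta,h(\zeta)+e^{N\zeta})$$
satisfies $F=0$ and $dF=-\lambda\,d\sigma$ there, with $\lambda\ge0$. In fact $\lambda>0$, because $C_N$ is transverse to $D$. Writing $dr_q=\operatorname{Re}(\mu\,d\zeta+\nu\,dw)$ and $\kappa=\mu+\nu h'$, we have
$$\kappa+N\nu g=-\lambda. \tag{3}$$
It suffices to prove that $F_{\tau\tau}>0$ at this point. Together with $F_\tau=0$ and $F_\sigma<0$, this gives $F>0$ at all other nearby points with $\sigma\le c$, whereas $F\le0$ on $Z$.

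Suppose that there are counterexamples with $N\to\infty$. Since $q\in U$, the numbers $g$ are bounded. Pass to a subsequence on one graph along which $\zeta$, $g$ and the weights converge. Boundedness of $g$ gives $\lim\sigma\le0$. If $\lim\sigma<0$, then $Ng\to0$, and the limit of (3) contradicts (c). Hence $\sigma\to0$.

By (3), $\operatorname{Re}(\nu g)\le O(1/N)$, so $(*)$ applies to the limit. Thus $|\nu|$ and $\operatorname{Re}\kappa$ are bounded below by a positive constant. Since $\kappa$ is bounded and $\lambda>0$, equation (3) gives $c_1>0$ with
$$-\operatorname{Re}(\nu g)\ge c_1|g|,\qquad N|g|\ge c_1.$$
With $V=(i,\,ih'+iNg)$, we have
$$F_{\tau\tau}=\operatorname{Hess}r(V,V)-\operatorname{Re}(\nu h'')-N^2\operatorname{Re}(\nu g).$$
The Hessian is bounded, and its restriction to the $w$-plane is bounded below by $-o(1)$. Therefore
$$F_{\tau\tau}\ge c_1N^2|g|-o(N^2|g|^2)-O(N|g|+1)>0$$
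for large $N$. This contradiction proves the claim.

**Step 6: discarding the new components.** Fix a large $N$. The set $Z$ is a compact surface with corners, and it lies strictly below the cut $\sigma_N=\eta$. Let $Z'$ be the union of its components that meet $Z_{-\eta}$. We show that $Z'$ has no bad point.

Suppose that $p\in Z'$ is bad. Then $\sigma_N(p)>-\eta$. Let $c$ be the least value for which the component $Q$ of $Z_c$ containing $p$ meets $Z_{-\eta}$. This minimum exists because a nested intersection of compact connected sets is connected.

The connected set $Q$ has more than one point, so it contains no isolated point of $Z_c$. By Step 5, $c>\sigma_N(p)$ and $Q$ has no bad point at level $c$. A partition of unity therefore gives a vector field on $C_N$, supported near $Q\cap\{\sigma_N=c\}$, whose forward flow preserves $Z$ and strictly decreases $\sigma_N$ on that set. A short flow moves $Q$ into $Z_{c'}$ for some $c'<c$, while fixing $p$ and $Z_{-\eta}$. This contradicts minimality.

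Shrink the neighbourhood of $D$ and discard the other components of $Z$. We obtain a curve $C'$ with $C'\cap D=Z'$. It is transverse to every $D[c]$, $|c|\le\eta$, and agrees with $C_N$ on $D[-\eta]$. Finally, add an increasing constant to $k_\eta$ until the cut is nowhere active. During this last deformation the cut never meets $C'$. By (2), $[D,C']=[D^-,C]$. ∎

### 3.3. Proof of Theorem 3.1

Cover $\rho^{-1}[a,b]$ by finitely many balls $U_j$ as above. Choose $\chi_j\ge0$, compactly supported in $U_j$, with $\sum\chi_j\le1$ and with equality near $\rho^{-1}[a,b]$. The domains
$$\Big\{\rho-t-\theta\sum_{i\le j}\chi_i\le0\Big\}$$
form a finite chain from $X_t$ to $X_{t+\theta}$. It suffices to cross each step of this chain whenever $0<\theta\le\theta_0$, with $\theta_0$ independent of $t$ and of the curve.

Write one step as $D_-=\{r_-\le0\}\subset D_0=\{r_0\le0\}$, where $r_0=r_--\theta\chi$ and $\operatorname{supp}\chi\Subset U$. For $p\in\operatorname{supp}\chi$, let $\ell_p$ be the affine Taylor polynomial of $r_-$ at $p$. Uniform convexity gives
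$$\ell_p(q)\le r_-(q)-c|q-p|^2\qquad(q\in\overline U). \tag{4}$$
On $D_0$ we have $r_-\le\theta$. Thus every $\ell_p$ is a cut if $\theta_0$ is small enough. This choice does not involve the curve.

Now let $C$ be transverse to $D_-$, and take $\epsilon>0$ small. The compact set $D_0\cap\{r_-\ge\epsilon\}$ lies in $\operatorname{supp}\chi$, so finitely many sets $\{\ell_p>0\}$ cover it. The corresponding cuts define a domain $P$ with
$$D_-\subset P\subset\{r_-<\epsilon\}.$$

Consider $P\cap\{r_-\le s\}$ for $|s|\le\epsilon$. At a boundary point, $|r_-|\le\epsilon$, and every active differential is within $O(\sqrt\epsilon)$ of $dr_-$. For a cut this follows from (4). For $r_0$ it follows from $\theta\chi\le\epsilon$ and $|d\chi|^2=O(\chi)$.

So these domains are cornered and $C$ is transverse to all of them. Hence $[P,C]=[D_-,C]$. Remove the cuts one at a time by Lemma 3.2. That lemma never changes $r_0$, so we end with a curve in exactly $D_0$, in the required class. ∎

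## 4. Crossing a critical point

Let $\varphi$ be elementary on $W=X_b\setminus\operatorname{int}X_a$. Let $S\subset X_a$ be admissible, with $\partial S\cap\Lambda(\varphi)=\emptyset$. Extend $S$ by the gradient lines through $\partial S$ and round the corner. This gives an admissible surface $E_\varphi(S)\subset X_b$. Its class is constant in families satisfying the disjointness condition.

**Proposition 4.1.** *If $[S]\in\mathcal C(X_a)$, then $[E_\varphi(S)]\in\mathcal C(X_b)$.*

*Proof.* Extend an isotopy from $S$ to a complex curve $C$ to an ambient isotopy that is contact on the boundary. It moves $\Lambda(\varphi)$ through isotropic spheres disjoint from the moving surface. By the theorem on moving attaching spheres, we may change $\varphi$ and assume that $S=C$. Normalize the boundary values of $\varphi$ to be $a$ and $b$.

Extend $\varphi$ slightly beyond $W$, and extend its stable disc $\Delta$ slightly below level $a$. Let $r$ be the distance to $\Delta$ in the Kähler metric. Choose $r_0$ small, so that $\{r\le r_0\}$ misses $E_\varphi(C)$ and $\partial X_b$. We construct $f\ge0$, vanishing for $r\ge r_0$, such that
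$$\psi=\varphi-f(r)$$
is less than $a$ on $\Delta$ and has regular, strictly pseudoconvex levels for all values in $[a,b]$.

Put $q=-f'\ge0$ and $e=\nabla r$, so that $\nabla\psi=\nabla\varphi+qe$. Near the critical point, $d\varphi(e)>0$ off $\Delta$. This holds because $\nabla\varphi$ is tangent to $\Delta$ and the normal Hessian is positive definite there. Elsewhere in the tube, $\nabla\varphi$ is nonzero and almost orthogonal to $e$. So the relevant levels are regular for any such $q$.

For a function $u$, write $L_u(v)=\operatorname{Hess}u(v,v)+\operatorname{Hess}u(Jv,Jv)$ for its Levi form. Let $v$ be a unit vector in the complex tangent line of a level of $\psi$. Then
$$L_\psi(v)=1+qL_r(v)+q'\big(dr(v)^2+dr(Jv)^2\big). \tag{5}$$
The standard expansion of the distance function is
$$\operatorname{Hess}r(v,v)=r^{-1}|\pi v|^2+O(1).$$
Here $\pi$ is orthogonal projection onto $(T\Delta\oplus\mathbb Re)^\perp$, with $T\Delta$ parallel translated along normal geodesics. Since $d\psi$ vanishes on $v$ and $Jv$, there is a constant $A$, independent of $q$, such that
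$$L_r(v)\ge-A,\qquad dr(v)^2+dr(Jv)^2\le\min(1,A/q^2). \tag{6}$$

For each $q_0>0$ there are $c,r_1>0$ such that
$$L_r(v)\ge c/r\qquad\text{if }q\ge q_0\text{ and }r\le r_1. \tag{7}$$
Otherwise, a limit as $r\to0$ would give a complex line in $T\Delta\oplus\mathbb Re$ orthogonal to a vector $n\in e+T\Delta$. Such a line meets $T\Delta$ nontrivially. Since $JT\Delta\perp T\Delta$, it contains $e$. This contradicts $\langle n,e\rangle=1$.

Now choose a smooth $q$ as $r$ decreases from $r_0$.

1. Increase $q$ from $0$ to a small $q_0\le1/(4A)$, keeping $|q'|\le1/4$.
2. Keep $q=q_0$ until $r\le r_1$.
3. Increase $q$ to a large number $Q$, keeping $|q'|\le cq^3/(Ar)$, and then keep it constant.

The last inequality is a form of Struwe's equation [CE2, §2]. Since $\int_{q_0}^\infty q^{-3}dq<\infty$ and $\int_0^{r_1}dr/r=\infty$, the increase can be completed at a radius $r_2>0$ independent of $Q$. By (5)–(7), $L_\psi(v)>0$ throughout. Also $f(0)\ge Qr_2$, so $\psi<a$ on $\Delta$ for large $Q$.

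The curve $C$ is a complex curve in $X'=X_a\cup\{\psi\le a\}$. Since $\psi=\varphi$ near $E_\varphi(C)\cap W$, transport along the levels of $\psi$ sends its class to $[E_\varphi(C)]$. Compose $\psi$ with a sufficiently convex nondecreasing function that is constant below a level slightly less than $a$, and extend by that constant. Theorem 3.1 now applies from $X'$ to $X_b$. ∎

## 5. Births and bands

We define two operations on an admissible surface $S$ in a domain $D$ with contact boundary.

### 5.1. The operations

**Birth.** Near a point of $\partial D\setminus\partial S$, choose coordinates with $D=\{t\le0\}$ and contact form $dv-2y\,dx$. Add the disc
$$\{v=xy,\ t=x^2+y^2-\delta\le0\}$$
for small $\delta>0$. Germs of such coordinates at a point form a connected space. So the resulting class is well defined, and it is constant in families.

**Band.** Let $\gamma:[-2,2]\to\partial D$ be an embedded Legendrian arc meeting $\partial S$ exactly at $\gamma(\pm1)$. Let $\rho$ be a defining function, zero on $\partial D$, and let $\alpha$ be a contact form. A *band chart* consists of smooth coordinates $z=x+iy$, $w=u+iv$ near $\gamma$ such that $\gamma(x)=(x,0)$ and $S=\{z=\pm1\}\cap D$. Along $\gamma$ we require:

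- $du=m\,d\rho$ with $m>0$;
- $dv|_{T\partial D}$ is a positive multiple of $\alpha$;
- $dx\wedge dy$ is positive on $\xi$;
- $\rho_{yy}>0$.

Such charts exist, also with parameters, because $TS$ is complementary to $\xi$ at $\gamma(\pm1)$. One may take $u=\rho-y^2$.

Their germs form a convex set. Indeed, the first three conditions make the differential triangular with positive diagonal, relative to the flag $T\gamma\subset\xi\subset T\partial D$. The last says that the Hessian of $m\rho-u$, which is intrinsic along $\gamma$, is positive on $\xi/T\gamma$. These conditions survive convex combinations.

In a band chart, $D$ has a defining function
$$r=u+k(x)y^2+O(|y|^3+|y||w|+|w|^2),\qquad k>0. \tag{8}$$
The complex structure of the chart therefore induces a contact form $\alpha'$ near $\gamma$. After rescaling, $\alpha'=\alpha$ along $\gamma$, and both differentials are positive on $\xi$ there.

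Choose a cutoff $\chi$ equal to one near $\gamma$, with small support and with $\operatorname{dist}(\cdot,\gamma)|d\chi|$ uniformly small. The forms $\alpha+s\chi(\alpha'-\alpha)$, $0\le s\le1$, are contact and positive on $\partial S$. Such cutoffs form a convex set. After transport, we may thus assume that $\alpha=\alpha'$ near $\gamma$.

**Lemma 5.1.** *In a sufficiently thin box $\{|x|\le2,\ |y|,|w|\le\eta\}$, the curves*
$$H_\epsilon=\{(z^2-1)w=\epsilon\},\qquad\epsilon>0,$$
*are transverse to $\partial D$. As $\epsilon\to0$, their parts in $D$ converge smoothly to $S$ away from $\gamma([-1,1])$. Both statements are uniform over compact families of charts.*

*Proof.* Suppose that there are tangency points with $y,w\to0$. Write $w'=dw/dz=-2zw/(z^2-1)$. By (8), tangency gives
$$w'=2iky(1+o(1))+O(|w|). \tag{9}$$

If $z\to x_0\ne\pm1$, then $w$ is asymptotically real. The equation $r=0$ gives $w=O(y^2)$, and in particular $y\ne0$. Hence $w'=O(y^2)$, contradicting (9).

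If $z\to\pm1$, put $Z=z\mp1$. Then $w\sim\pm\epsilon/(2Z)$ and $w'\sim-w/Z$. So (9) gives $y\ne0$ and $w\sim-2ikyZ$. Comparing the two expressions for $w$ shows that $Z^2$ is asymptotically imaginary. Since $\operatorname{Im}Z=y$, this gives $|Z|=O(|y|)$. Thus $w=O(y^2)$ and $u=2ky^2+o(y^2)$. Then $r=3ky^2+o(y^2)\ne0$, a contradiction.

For convergence, note that $\{w=0\}$ meets $D$ only along $y=0$. Near such a point with $|x|>1$, the number $w=\epsilon/(z^2-1)$ has argument near zero, so $r>0$. Near points of $S$ with $w\neq0$, smooth convergence follows from the implicit function theorem. ∎

For small $\epsilon$, replace $S$ by $H_\epsilon$ in the box, interpolating with a cutoff near the edge of the box. This attaches a band to $S$. Denote the resulting class by $b_\gamma(S)$. By Lemma 5.1 and convexity of the choices, it is well defined and constant in families of $(D,\xi,S,\gamma)$.

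### 5.2. Critical points of ascending surfaces

**Lemma 5.2.** *Suppose that a positive ascending surface $\Sigma$ has exactly one critical point on a regular level $c$ of $\rho$. Up to transport, its class just above $c$ is obtained from its class just below $c$ by a birth or a band.*

*Proof.* Use Gray's theorem to identify nearby levels contactomorphically. Near the critical point, choose coordinates $(x,y,v,t)$ with $t=\rho-c$ and contact form $dv-2y\,dx$. The surface is a graph $(v,t)=(P,Q)(x,y)$, where $P$ and $Q$ have vanishing 1-jets at the origin. It is oriented by $dx\wedge dy$, and
$$\Theta(P,Q):=\frac{dQ\wedge(dP-2y\,dx)}{dx\wedge dy}>0$$
away from the origin. A local maximum is impossible, by Stokes' theorem on a small disc bounded by a level circle.

Call a pair of quadratic forms *good* if its $\Theta$ is positive definite. For a fixed positive definite or indefinite $Q$, the good $P$ form a nonempty convex open set. To see that it is nonempty, make an area-preserving linear change so that $Q=q(y^2\pm x^2)$ with $q>0$. This changes $y\,dx$ by the differential of a quadratic form. Then $P=\pm xy$ works. Consequently, the good pairs of each index form a path-connected space.

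We can deform $\Sigma$ near the critical point to any chosen good pair of the same index, as follows.

First choose $P_0$ good for the quadratic part of $Q$. Replace $P$ by $P+\epsilon\chi(P_0-P)$, where $\chi$ is a cutoff with small support, equal to one near the origin, and $\epsilon$ is small. This preserves $\Theta>0$ and makes the 2-jet good.

Next join this 2-jet to the chosen pair by a path $(P_s,Q_s)$ of good pairs. If $R$ is the higher-order remainder, use the graph of $(P_s,Q_s)+(1-s)R$. Here $s$ is a function of $z=x+iy$ that equals one near the origin, has very small support, and has $|z||ds|$ uniformly small. The resulting errors in the differentials are small multiples of $|z|$, so $\Theta>0$ persists. Scaling $s$ from zero gives an isotopy through positive ascending surfaces.

For a minimum, choose $(P,Q)=(xy,x^2+y^2)$. This is a birth.

For a saddle, choose $(P,Q)=(-2xy,2y^2-x^2)$, for which $\Theta=4x^2+16y^2$. Put $w=u+iv$ with $u=t-y^2$. Then $X_c=\{u+y^2\le0\}$ locally, its contact structure is the one induced by $(z,w)$, and $\Sigma=\{w=-z^2\}$.

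Translate $\Sigma\cap X_{c-s}$ in the collar to a surface $\Sigma_s\subset X_c$, for $|s|\le\delta$ with $\delta$ small. In a fixed box, $\Sigma_s=\{w+z^2=s\}$. Replace it there by
$$(w+z^2-s)w=\epsilon. \tag{10}$$
As in Lemma 5.1, the part of (10) in $X_c$ converges smoothly to $\Sigma_s$ away from $\{w=0,\ y=0,\ x^2\le s\}$. We can therefore patch near the edge of the box, uniformly in $s$.

Each curve (10) is smooth, since a singular point would have $z=0$, $w^2=-\epsilon$ and $2w=s$. It is also transverse to the boundary. Indeed, a tangency would satisfy
$$u=-y^2,\qquad z=-iy(1+\epsilon/w^2),\qquad 2xy=-v(1+\epsilon/|w|^2),$$
where the last equation is the imaginary part of (10) divided by $w$. If $y=0$, these equations give $w=0$, which is impossible. Otherwise $\epsilon/w^2=-2+ix/y$. Since $u<0$, the number $x/y$ is then a positive multiple of $v$, while $xy$ is a negative multiple of $v$. Hence $v=0$. But then $\epsilon/w^2>0$, a contradiction.

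Thus (10) gives an isotopy as $s$ varies. For $s=-\delta$, it is a small perturbation of $\Sigma_{-\delta}$. For $s=\delta$, it is the band operation on $\Sigma_\delta$ in the band chart
$$z'=z/\sqrt{\delta-w},\qquad w'=(\delta-w)w.$$
This proves the lemma. ∎

### 5.3. Holomorphic births and bands

**Proposition 5.3.** *Suppose that $[t,t']$ contains no critical value of $\rho$, where $t<t'$. A birth or band applied to a class in $\mathcal C(X_t)$, followed by transport, gives a class in $\mathcal C(X_{t'})$.*

*Proof.* After an ambient isotopy, the operation is performed on a complex curve $C$. Normalize $t=0$.

For a birth at $p$, take the local zero set of the Levi polynomial of $\rho$ at $p$. This is a smooth complex curve on which $\rho$ has a nondegenerate minimum at $p$. Its union with $C$ is a complex curve in $X_\delta$ for small $\delta>0$. By the proof of Lemma 5.2, it represents the birth at $p$. Apply Theorem 3.1.

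For a band, extend $\gamma$ to a Legendrian knot $\Lambda:\mathbb R/6\mathbb Z\to\partial X_0$ meeting $C$ only at $\Lambda(\pm1)$. Choose a vector field $\nu$ along it with $2\partial\rho(\nu)=1$. Approximate $(\Lambda,\nu)$ in $C^\infty$ by real-analytic data, keeping $\Lambda(\pm1)$ fixed. Then change $\rho$ slightly near the knot, prescribing its 1-jet, to restore
$$\rho|_\Lambda=0,\qquad\partial\rho(\Lambda')=0,\qquad2\partial\rho(\nu)=1.$$
This does not change $X_{t'}$ or the class to be realized there. Indeed, a diffeomorphism close to the identity matches the old and new triples $(X_0,C,\gamma)$, and the two contact forms can then be interpolated linearly.

Complexification gives holomorphic coordinates $(z,w)\in(\mathbb C/6\mathbb Z)\times\mathbb C$ near $\Lambda=\{y=0,w=0\}$, in which $\rho$ has the form (8). There, $C$ consists of two graphs over the $w$-axis. Replacing $z$ by $z+A(w)+B(w)\sin(\pi z/3)$, for suitable holomorphic $A,B$ vanishing at zero, makes these graphs $z=\pm1$.

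For small $\delta$, both $C$ and the annulus $P=\{w=0\}$ define closed curves in the Stein manifold $\Omega=\{\rho<\delta\}$. Moreover, $P\cap X_0=\Lambda$. Let $s$ be the canonical section of $\mathcal O_\Omega(C+P)$. Near $P$, write
$$s=f(z)\,w\,e,\qquad f(z)=\tfrac12-\cos(\pi z/3),$$
where $e$ is a nowhere vanishing section. By Cartan's Theorem B, there is a section $\sigma$ over $\Omega$ with $\sigma|_P=e|_P$. Put $C_\epsilon=\{s=\epsilon\sigma\}$.

Away from $\Lambda$, this curve converges smoothly to $C$ on $X_0$. Near $\gamma$, it is exactly $H_\epsilon$ in the holomorphic band chart
$$\Big(z,\ \frac{f(z)}{z^2-1}\,\frac e\sigma\,w\Big).$$
Near the rest of $\Lambda$, the function $f$ is almost positive real. So $w$ has argument near zero on $C_\epsilon$, and (8) shows that $C_\epsilon$ misses $X_0$ there.

Hence $C_\epsilon$ is a complex curve in $X_0$ representing $b_\gamma(C)$. Apply Theorem 3.1 to the perturbed function. ∎

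## 6. Proofs of the main results

Let $\rho$ be Morse with distinct critical values. For regular $t$, let $\mathcal Q(X_t)$ consist of the classes obtained from the empty surface, at a level below $\min\rho$, by finitely many of the following moves:

1. upward transport across an interval of regular values;
2. a birth or a band, followed by such a transport to a strictly higher level;
3. the extension $E_\rho$ across one critical value.

Theorem 3.1 and Propositions 4.1 and 5.3 give
$$\mathcal Q(X_t)\subset\mathcal C(X_t). \tag{11}$$

**Proof of Theorem A.** One direction was proved in Section 2. For the other, let $\Sigma$ be positive ascending. Perturb $\rho$ near its critical points, which $\Sigma$ avoids, so that its critical values are distinct. Next add small cutoff functions, constant near the critical points, to the local height functions $Q$ of $\Sigma$. This makes all critical values of $\rho$ and $\rho|_\Sigma$ distinct.

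Between these values, the class of $\Sigma\cap X_t$ changes by move 1. At a critical value of $\rho|_\Sigma$, it changes by move 2, by Lemma 5.2.

Around a critical value of $\rho$, choose $[a,b]$ so short that $\Sigma$ misses the stable and unstable discs in $\rho^{-1}[a,b]$. The gradient flow identifies their complement with $(\partial X_a\setminus\Lambda(\rho))\times[a,b]$, with the same contact structure on each level. In this product, $\Sigma$ is the trace of a transverse isotopy $K_t$. The traces of $K_{a+s(t-a)}$, $0\le s\le1$, give an isotopy between $E_\rho(\Sigma\cap X_a)$ and $\Sigma\cap X_b$. This is move 3.

Thus $[\Sigma]\in\mathcal Q(X)$, and (11) completes the proof. ∎

Together with Section 2, this argument shows that
$$\mathcal C(X)=\mathcal Q(X) \tag{12}$$
for every choice of $\rho$ that is Morse with distinct critical values.

**Proof of Theorem B.** Fix $s_0$ and choose such a function $\rho$ for $J_{s_0}$. It remains strictly psh for all $s$ in an interval about $s_0$. We claim that $\mathcal Q(X,J_s)$ is constant under transport on this interval.

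Moves 1 and 2 commute with deformation of the contact structures. For move 3, the attaching spheres form a smooth family of isotropic spheres in the varying contact levels. Gray's theorem and isotropic isotopy extension carry the surface along while keeping its boundary disjoint from them. The resulting extensions $E_\rho$ form a smooth family of admissible surfaces.

So any sequence of moves for one parameter gives a corresponding sequence for every other parameter in the interval. This proves the claim. Now use (12) and compactness of $[0,1]$. ∎

**Proof of Corollary C.** Combine Theorem A with [H, Corollary 5.3], quoted in the introduction. If necessary, first make $\rho$ Morse by a perturbation away from the ascending surface. The last assertion follows from Theorem B. ∎

**Proof of Corollary D.** We show by induction over the critical values that every class in $H^2(X_t;\mathbb Z)$ is Poincaré dual to a disjoint union of discs whose isotopy class lies in $\mathcal Q(X_t)$.

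Suppose that $[a,b]$ contains one critical value, and let $h\in H^2(X_b)$. Represent $h|_{X_a}$ by such a union $S$, with boundary disjoint from the attaching sphere $\Lambda$. The dual of $E_\rho(S)$ differs from $h$ by an element in the image of $H^2(X_b,X_a)$. This image is zero unless the index is two. In that case it is generated by the dual of the unstable disc.

A birth disc projects to the disc $\{v=xy,\ x^2+y^2\le\delta\}$ in the boundary. For $0<|y_0|<\sqrt\delta$, the Legendrian line $\{y=y_0,\ v=2y_0x\}$ meets this disc once, transversally, with sign determined by the sign of $y_0$. Choose Darboux coordinates in which $\Lambda$ is this line. After extension by $E_\rho$, the birth disc then represents the unstable disc with either prescribed sign. Adding finitely many such discs corrects the difference and completes the induction.

Just below the top level, join the discs by a tree of bands, first adding a birth if there are none. This is possible because the boundary of a connected Stein domain of complex dimension two is connected. The result is a single disc in the same relative homology class. By (11), it is isotopic to a complex curve in $X$. ∎

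## References

[AL] A. Alarcón and F. J. López, *Proper holomorphic embeddings of Riemann surfaces with arbitrary topology into $\mathbb C^2$*, J. Geom. Anal. 23 (2013).

[ACRZ] R. Aranda, P. Cahn, A. Roy and M. Zhang, *Decompositions and diagrams of symplectic surfaces in Weinstein domains*, arXiv:2609.00163.

[BO] M. Boileau and S. Orevkov, *Quasi-positivité d'une courbe analytique dans une boule pseudo-convexe*, C. R. Acad. Sci. Paris Sér. I Math. 332 (2001), 825–830.

[BRW] J. Breen, A. Roy and L. Wang, *Nearly Lefschetz fibrations, Stein structures, and regular Lagrangians*, arXiv:2610.08440.

[CE1] K. Cieliebak and Y. Eliashberg, *From Stein to Weinstein and Back*, AMS Colloquium Publications 59, 2012.

[CE2] K. Cieliebak and Y. Eliashberg, *Stein structures: existence and flexibility*, arXiv:1305.1619.

[E] Y. Eliashberg, *Topological characterization of Stein manifolds of dimension $>2$*, Internat. J. Math. 1 (1990), 29–46.

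[F] F. Forstnerič, *Noncritical holomorphic functions on Stein manifolds*, Acta Math. 191 (2003), 143–189.

[FW] F. Forstnerič and E. F. Wold, *Bordered Riemann surfaces in $\mathbb C^2$*, J. Math. Pures Appl. 91 (2009), 100–114.

[H] K. Hayden, *Quasipositive links and Stein surfaces*, Geom. Topol. 25 (2021), 1441–1477; arXiv:1703.10150.

[R] L. Rudolph, *Algebraic functions and closed braids*, Topology 22 (1983), 191–202.
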